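# The relay channel and the interference channel have no single-letter capacity formula

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the capacity of the three-node discrete memoryless relay channel is not given by any single-letter or $k$-letter formula whose auxiliary random variables have bounded alphabets. This holds already for the binary erasure relay channel. The same is true of the capacity region of the two-user interference channel, and of the capacity of a channel with rate-limited state information at the receiver. In particular, the 1983 conjecture of Ahlswede and Han is false.

The proof determines the first three terms of the capacity in a weak-signal limit, with a converse valid for all codes. The third coefficient has a corner at every integer $2,3,4,\dots$. By the o-minimality of the real exponential field, no finite formula can produce such a function.

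## 1. Introduction

Sanderovich, Peleg and Shamai [1] studied a receiver that fights unknown interference with the help of relays connected to it by finite-rate links. In their basic case, one relay observes only the interference. They found the scaling laws of the Gaussian version of this problem.

For finite alphabets, the exact capacity in that basic case is the subject of a conjecture of Ahlswede and Han [2]. It is a special case of the capacity problem for the relay channel, open since van der Meulen [3]. The goal in these problems, as for the interference channel, has been a *single-letter formula*: an optimization of information quantities over finitely many random variables with bounded alphabets.

**Best previous results.**

- *Relay channel.* Cover and El Gamal [4] gave the cut-set bound and the basic lower bounds. El Gamal, Gohari and Nair [5] strengthened the cut-set bound. The capacity is unknown even for the erasure relay channel, for which Mondelli, Hassani and Urbanke [6] improved the lower bounds. A recently proposed general characterization [7] was refuted by Shiu [8].
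- *Ahlswede–Han conjecture.* It was confirmed for special classes by Cover and Kim [9], by Aleksic, Razaghi and Yu [10], and by Tandon and Ulukus [11]. General upper bounds appear in [11] and [5].
- *Interference channel.* Nair, Xia and Yazdanpanah [13] showed that the Han–Kobayashi region [12] can be smaller than its two-letter extension. Huang, Liu and Liu [14] recently did the same for Marton's broadcast region. Such results eliminate one candidate formula at a time.
- *Existence of formulas.* Körner [15] raised the question of what single-letterization means and whether it is always possible. Agarwal [16] excluded a class of finite-letter formulas for channels *with memory*, using uncomputability. In the other direction, Li [17] gave first-order formulas for general networks, using auxiliary variables with unbounded alphabets.

**What is new.** We eliminate all bounded-alphabet formulas at once, for all three problems. To my knowledge, no such result was known for the memoryless relay or interference channel. The main technical step is Lemma 5, a converse that extracts an integer-valued repetition number from an arbitrary code.

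Logarithms are to base 2, and $h$ is the binary entropy function. Capacity refers to vanishing average error probability.

## 2. Results

### 2.1 Finite-letter formulas

A subset of $\mathbb R^d$ is *definable* if it is described by a finite formula built from real constants, real variables, $+$, $\times$, $\exp$, $=$, $<$, Boolean connectives and quantifiers over $\mathbb R$. A function is definable if its graph is.

Fix the channel alphabets. A capacity problem has a **finite-letter formula** if the set
$$\{(\text{transition probabilities},\ \text{link rates},\ \text{rates in the capacity region})\}$$
is definable.

This includes every single-letter characterization with cardinality bounds, for the following reasons.

- A joint distribution on fixed finite alphabets is a point of a simplex.
- Its entropies are definable functions.
- Independence and Markov conditions are polynomial equations.
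- Suprema, infima, unions and intersections over such distributions preserve definability, however they are nested. So do closures and convex hulls.

It also includes $k$-letter expressions. Both $k$ and the cardinality bounds may depend arbitrarily on the channel alphabets.

We use one result from outside information theory.

**Wilkie's theorem** [18]. *Every definable subset of $\mathbb R$ is a finite union of points and intervals.*

Our main result is the following. A *primitive* relay channel is one whose relay reaches the destination over a separate noiseless link.

**Theorem 1.** *None of the following has a finite-letter formula.*

1. *The capacity of the primitive relay channel with binary input and ternary outputs.*
2. *The capacity of the general discrete memoryless relay channel with binary inputs and output alphabets of sizes 3 (relay) and 9 (destination).*
3. *The capacity of a channel with rate-limited state information at the receiver, with input, state and output alphabets of sizes 2, 3 and 9.*
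4. *The capacity region of the two-user interference channel with input alphabets of sizes 2 and 3 and output alphabets of sizes 9 and 3.*

Consequently, every finite-letter inner bound and every finite-letter outer bound for these problems is loose on some channel with these alphabets. This applies, for example, to the $k$-letter Han–Kobayashi region for every $k$.

### 2.2 Three channels

Write $\mathbb F_3=\{0,1,-1\}$. The input is $X\in\{1,-1\}$. Let $A\sim\mathrm{Bern}(t)$ and $D\sim\mathrm{Bern}(s)$ be independent channel noises, and put
$$Y=AX,\qquad Z=DX .$$
Thus $Y$ and $Z$ are outputs of independent erasure channels, with $0$ as the erasure symbol. For $(s,t,r)\in(0,1)^3$ we consider three memoryless channels.

**(R) Erasure relay channel.** The relay observes $Y$ and has a link of rate $r$ to the destination, which observes $Z$. The capacity is $C_{\rm R}(s,t,r)$.

**(H) Helper that observes only interference.** The interference $J$ is uniform on $\mathbb F_3$ and independent of everything else. A helper observes $J$ and has a link of rate $r$ to the destination, which observes $(J+Y,Z)$. The capacity is $C_{\rm H}(s,t,r)$.

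This is a finite-alphabet version of Case A of [1]. It is also a two-relay decentralized network, in which one relay forwards $(J+Y,Z)$ over a link of rate $\log 9$.

**(I) Interference channel.** User 1 sends $X$ and user 2 sends $J\in\mathbb F_3$. Receiver 1 observes $(J+Y,Z)$ and receiver 2 observes $J$. Let $C_{\rm I}(s,t,r)$ be the largest $R_1$ such that $(R_1,\log 3-r)$ lies in the capacity region.

Define a continuous function $\psi$ on $[1,\infty)$ by
$$\psi(\lambda)=m+\frac{\log(\lambda/m)}{\log(1+1/m)}\qquad(m\le\lambda\le m+1,\quad m=1,2,\dots).$$
By strict concavity of the logarithm,
$$\psi(\lambda)\ge\lambda,\quad\text{with equality if and only if $\lambda$ is an integer.}\tag{1}$$

**Theorem 2.** *Fix $\lambda\ge1$ and let*
$$s=\varepsilon^2,\qquad t=\varepsilon^3,\qquad r=t\log\frac{2e}{\lambda t}.\tag{2}$$
*Each $C\in\{C_{\rm R},C_{\rm H},C_{\rm I}\}$ satisfies, as $\varepsilon\to0$,*
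$$C(s,t,r)=\varepsilon^2+\varepsilon^3-\frac{\psi(\lambda)-1}{2}\,\varepsilon^4+o(\varepsilon^4).\tag{3}$$
*The same holds for (R) if the link is replaced by a separate binary erasure channel of capacity $r$, used strictly causally by the relay.*

The mechanism is as follows. In (R), most of the link rate is spent on the *positions* of the symbols that the relay sees. If the source repeats each symbol $m$ times, the relay saves $\log m$ bits per position. The price is that the destination sees some symbols twice, which costs about $(m-1)s^2/2$ in rate. The converse shows that no code can imitate repetition by a non-integer factor, except by time sharing.

Ahlswede and Han conjectured that a channel with input $X$, i.i.d. state $S$, output $O$ and helper link of rate $r$ has capacity
$$\max\big\{I(X;O\mid\hat S):\ I(S;\hat S\mid O)\le r\big\},\tag{4}$$
where the maximum is over $p(x)\,p(\hat s|s)$ with $|\hat{\mathcal S}|\le|\mathcal S|+1$. See [2, Section V] and [9, Section 8]. Theorem 1 refutes this, with or without time sharing. We can also say where it fails.

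**Corollary 3.** *Let $k\ge1$ be an integer and let $\lambda>k$. For all sufficiently small $\varepsilon$, the capacity of (H) with parameters (2) strictly exceeds the normalized $k$-letter version of (4), even with no bound on the finite alphabet of $\hat S$.*

### 2.3 Proof of Theorem 1 from Theorem 2

The transition probabilities of our channels are polynomials in $s,t,r$. Items 1–4 of Theorem 1 contain, respectively, (R), its erasure-link version, (H) and (I). A finite-letter formula for any item would therefore give a definable function $C$ satisfying (3).

A limit statement is a first-order statement. Hence the set
$$\left\{\lambda\ge1:\ \lim_{\varepsilon\downarrow0}\frac{\varepsilon^2+\varepsilon^3-C\big(\varepsilon^2,\varepsilon^3,\varepsilon^3\log\frac{2e}{\lambda\varepsilon^3}\big)}{\varepsilon^4}=\frac{\lambda-1}{2}\right\}$$
would be definable. By (1) and (3), this set is $\{1,2,3,\dots\}$, contradicting Wilkie's theorem. ∎

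The same argument shows that no definable function approximates these capacities to within $o(\varepsilon^4)$ along all the curves (2).

## 3. Achievability in Theorem 2

Fix $m\ge1$. Use $\ell$ blocks of $m$ channel uses, and send one symbol $\xi\in\{\pm1\}$ throughout each block. Draw the length-$\ell$ codewords with independent uniform entries.

Let $\bar Y,\bar J\in\mathbb F_3^\ell$ be the vectors of block sums of $Y$ and $J$. Averaged over the codebook, $\bar Y$ is i.i.d.

Fix $\delta>0$. Let $M$ be a uniformly random matrix over $\mathbb F_3$ with $\ell$ columns and $\lceil\ell(H(\bar Y_1)+\delta)/\log3\rceil$ rows. Two distinct vectors have the same image with probability at most $2^{-\ell(H(\bar Y_1)+\delta)}$. By a union bound over typical sequences, $\bar Y$ can be recovered from $M\bar Y$ with error probability tending to zero as $\ell\to\infty$.

In each channel the receiver can obtain $M\bar Y$. We use linearity as Körner and Marton [19] do; it plays the role of the modulo operation in [1].

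- In (R), the relay sends $M\bar Y$.
- In (H), the helper sends $M\bar J$. The destination subtracts it from $M(\bar J+\bar Y)$.
- In (I), user 2 takes as its code all sequences with $M\bar J=0$. Receiver 2 makes no errors, and receiver 1 computes $M(\bar J+\bar Y)=M\bar Y$.

For small $\delta$, each of these meets its rate requirement whenever $r>r_m:=H(\bar Y_1)/m$. In the erasure-link version of (R), the relay sends its message with an erasure code during the next codeword. The delay costs no rate asymptotically.

The receiver now decodes over the memoryless channel $\xi\mapsto(\bar Y_1,Z_1,\dots,Z_m)$. Both error probabilities vanish on average over the codebook and $M$, so some fixed choice works. Every rate below
$$R_m:=\frac1m I(\xi;\bar Y_1,Z_1,\dots,Z_m)=\frac{1-(1-s)^m+(1-s)^m I(\xi;\bar Y_1)}{m}$$
is achieved.

The sum $\bar Y_1$ equals $\xi$ with probability $mt+O(t^2)$, equals $-\xi$ with probability $O(t^2)$, and is otherwise $0$. Thus $I(\xi;\bar Y_1)=mt+O(t^2\log(1/t))$, and for fixed $m$,
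$$r_m=t\log\frac{2e}{mt}+o(t),\qquad R_m=s+t-\frac{m-1}{2}s^2+O(\varepsilon^5).$$

Given $\lambda'>\lambda$, write $\log\lambda'=(1-\theta)\log m+\theta\log(m+1)$ with $\theta\in[0,1]$. Then $m+\theta=\psi(\lambda')$. Time sharing between the schemes for $m$ and $m+1$ needs link rate
$$t\log\frac{2e}{\lambda' t}+o(t),$$
which is less than $r$ for small $\varepsilon$. It achieves the rate $s+t-\frac12(\psi(\lambda')-1)s^2+O(\varepsilon^5)$. Letting $\lambda'\downarrow\lambda$ proves the lower bound in (3).

## 4. The converse

From now on $X$ is an arbitrary random vector in $\{\pm1\}^n$.

A *$u$-mask* is a vector of $n$ independent $\mathrm{Bern}(u)$ entries. We identify it with its support in $[n]$. Products of vectors are coordinatewise. Thus $Y=AX$ and $Z=DX$, where the $t$-mask $A$, the $s$-mask $D$ and $X$ are independent. Note that $Y$ determines $A$.

The parameters are those of (2), so $s^2=\varepsilon t$. **All $O(\cdot)$ and $o(\cdot)$ terms refer to $\varepsilon\to0$ and are uniform in $n$ and in the distributions involved.** They may depend on constants declared fixed.

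Call $(X,V)$ *admissible* if $V$ is finite-valued, $(X,D)\to Y\to V$ is a Markov chain, and
$$I(Y;V)\le n(r+s^2).$$
Define the *loss* of the pair as
$$\Delta=s+t-\tfrac1n I(X;V,Z).$$

**Proposition 4.** *Fix $\lambda\ge1$.*

*(a) Every admissible pair satisfies $\Delta\ge\frac12\big(\psi(\lambda)-1-o(1)\big)s^2$.*

*(b) Fix an integer $k<\lambda$. Among admissible pairs in which $X$ consists of independent blocks of length at most $k$, the infimum of $\Delta/s^2$ tends to infinity as $\varepsilon\to0$.*

### 4.1 Codes give admissible pairs

Fix $\varepsilon$, and take a sequence of codes with error probability tending to zero. Let $X$ be the transmitted codeword.

- In (R), let $V$ be everything the destination receives from the relay. Then $I(Y;V)\le nr$ for either kind of link.
- In (H), let $V=(J+Y,f(J))$, where $f(J)$ is the helper's message. Since $J+Y$ is independent of $Y$, we have $I(Y;V)\le H(f(J))\le nr$.
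- In (I), let $V=J+Y$, where $J$ is the codeword of user 2. Suppose that user's rate is at least $\log3-r-s^2/2$. Fano's inequality gives $H(J)\ge n(\log3-r-s^2)$ for large $n$. Hence $I(Y;V)=H(J+Y)-H(J)\le n(r+s^2)$.

In each case $V$ is produced from $Y$ and independent randomness, and the decoder sees $(V,Z)$. By Fano's inequality, the rate carried by $X$ is at most $\limsup_n I(X;V,Z)/n$. So Proposition 4(a) gives the upper bound in (3) and completes the proof of Theorem 2.

**Proof of Corollary 3.** Take $n=k$ and any feasible choice of $X$ and $\hat J$ in the $k$-letter version of (4). Put $V=(J+Y,\hat J)$. Since $\hat J$ is independent of $X$, the objective equals $I(X;V,Z)/k$.

Since $J+Y$ is independent of $(Y,Z)$,
$$I(Y;V\mid Z)=I(J;\hat J\mid J+Y,Z)\le kr.$$
Also,
$$I(Z;V)\le I(Z;Y)\le\mathbb E\min(|A|,|D|)\le\mathbb E|A||D|=k^2st.$$
The Markov chain gives $I(Y;V)=I(Y;V\mid Z)+I(Z;V)$. So the pair is admissible once $\varepsilon\le1/k$.

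By Proposition 4(b), the $k$-letter value falls short of $s+t$ by an unbounded multiple of $s^2$. By Section 3, the capacity falls short by only $O(s^2)$. ∎

### 4.2 Reduction to an integrality lemma

For a $u$-mask $U$ independent of $X$, put
$$N(u)=\frac1n\sum_{j=1}^n\big[1-H(X_j\mid UX)\big].$$
This measures the fraction of coordinates revealed by a random sample of density $u$. For $m$-fold repetition and small $u$, it is about $mu$.

**Lemma 5.** *Fix $\lambda\ge1$, $B\ge1$ and $\alpha\in(0,1)$. Let $X\to Y\to V$ be a Markov chain, let $\alpha s\le u\le s$, and suppose*
$$I(X;Y\mid V)\le B\varepsilon tn,\qquad H(Y\mid X,V)\ge tn(\log\lambda-B\varepsilon),\qquad N(u)\le Bu.\tag{5}$$
*Then there is a random variable $d$ with values in the positive integers such that*
$$\mathbb E\log d\ge\log\lambda-o(1),\qquad \mathbb E\,d\le \frac{N(u)}{u}+o(1).$$
*If $X$ consists of independent blocks of length at most $k$, then $d\le k$.*

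**Proof of Proposition 4, assuming Lemma 5.** Suppose $\Delta\le B_0s^2$ for a fixed $B_0\ge 1$.

We first check the first two conditions in (5). We have $I(X;Z)\le ns$ and $I(X;Y)\le nt$. By the Markov chains,
$$I(X;V)\ge I(X;V\mid Z)\ge n(t-B_0s^2),$$
$$I(X;Y\mid V)=I(X;Y)-I(X;V)\le B_0\varepsilon tn.$$
Since $h(t)=t\log(e/t)+O(t^2)$, for small $\varepsilon$ we also have
$$H(Y\mid X,V)=nh(t)-I(Y;V)+I(X;V)\ge tn\big(\log\lambda-(B_0+2)\varepsilon\big).$$
So both conditions hold with $B=4B_0+2$.

Next we bound $\Delta$ in terms of $N$, using the derivative identity behind the area theorem [20]. Let
$$\varphi(u)=\frac1n I(X;UX)=\frac1n\sum_{S\subseteq[n]}u^{|S|}(1-u)^{n-|S|}H(X_S).$$
Differentiating gives
$$\varphi'(u)=\frac1n\sum_j H\big(X_j\mid (UX)_{[n]\setminus j}\big)\in[0,1].$$
Therefore $1-N(u)=(1-u)\varphi'(u)$, and so $1-\varphi'(u)\ge N(u)-u$.

Moreover, $I(X;V,Z)\le I(X;Y,Z)=n\varphi(s+t-st)\le n\varphi(s+t)$. Hence, for every $\alpha\in(0,1)$,
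$$\Delta\ge\int_0^{s+t}(1-\varphi'(u))\,du\ge\int_{\alpha s}^{s}(N(u)-u)\,du.\tag{6}$$

*(a)* We may assume $\Delta\le B_0s^2$ with $B_0=\psi(\lambda)$, since otherwise there is nothing to prove. Let $m=\lfloor\lambda\rfloor$. By concavity of the logarithm, every positive **integer** $d$ satisfies
$$d\ge m+\frac{\log(d/m)}{\log(1+1/m)}.\tag{7}$$

Fix $\alpha$ and let $u\in[\alpha s,s]$. If $N(u)>Bu$, then $N(u)\ge\psi(\lambda)u$. Otherwise Lemma 5 applies, and taking expectations in (7) gives $N(u)\ge(\psi(\lambda)-o(1))u$. By (6),
$$\Delta\ge\tfrac12(1-\alpha^2)\big(\psi(\lambda)-1-o(1)\big)s^2.$$
Since $\alpha$ is arbitrary, (a) follows.

*(b)* Suppose $\Delta\le B_0s^2$ for some fixed $B_0$ along a sequence $\varepsilon\to0$. By (6), some $u\in[s/2,s]$ has $N(u)-u\le2B_0s$, and so $N(u)\le Bu$. Lemma 5 then gives $\log k\ge\log\lambda-o(1)$, a contradiction. ∎

## 5. Proof of Lemma 5

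The second condition in (5) says that $V$ leaves the relay's mask uncertain. The first says that this uncertainty hardly matters for learning $X$. We will draw a second mask compatible with the same $V$, and show that the two masks are almost perfectly matched in a graph that depends only on $X$. The integer $d$ will be a degree in this graph.

Put $\kappa=\varepsilon^{1/4}$, and take $\varepsilon$ small.

### Step 1. Reveal a few coordinates

This is the pinning argument of [21, 22]. Let $\ell=\lceil\kappa n\rceil$. For every ordering $\pi$ of $[n]$, the chain rule gives
$$\sum_{i=1}^{\ell}I\big(X;Y_{\pi(i)}\mid V,Y_{\pi(1)},\dots,Y_{\pi(i-1)}\big)\le B\varepsilon tn.$$
Average over $\pi$. It follows that there is a fixed set $T$, with $|T|\le\ell-1<\kappa n$, such that the average of $I(X;Y_j\mid V,Y_T)$ over $j\notin T$ is at most $B\varepsilon t/\kappa$. For $j\in T$ this quantity is zero.

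Set $W=(V,Y_T)$. Then $X\to Y\to W$ is a Markov chain, and
$$\sum_j I(X;Y_j\mid W)\le B\kappa^3tn,\tag{8}$$
$$H(Y\mid X,W)\ge H(Y\mid X,V)-\kappa nh(t)\ge tn(\log\lambda-o(1)).\tag{9}$$

### Step 2. Resample the mask

As in the copy construction of [23], let $Y'$ be a conditionally independent copy of $Y$ given $(X,W)$. Then $(X,W,Y')$ has the same law as $(X,W,Y)$. In particular $Y'=A'X$, where $A'$ is a $t$-mask independent of $X$. The masks $A$ and $A'$ are in general dependent on each other. By (9),
$$H(A\mid X,A')\ge H(A\mid X,W,A')=H(Y\mid X,W)\ge tn(\log\lambda-o(1)).\tag{10}$$

Define $w\in(0,1)$ by $(1-w)(1-t)=1-u$. Let $F$ be a $w$-mask independent of everything so far. Then $U=A\cup F$ is a $u$-mask independent of $X$.

For $x$ in the support of $X$ and $S\subseteq[n]$, define
$$P_j(x,S)=\Pr(X_j=x_j\mid X_S=x_S),\qquad g_j(x,S)=\mathbf 1\{P_j(x,S)\ge1-\kappa\}.$$
Also define
$$G_j(x,A)=\mathbb E_F\,g_j(x,A\cup F),\qquad p_j(x)=\mathbb E_U\,g_j(x,U).$$

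We have $H(X_j\mid UX)=\mathbb E\,h(P_j(X,U))$, and $1-h(P_j)\ge(1-h(\kappa))g_j$ pointwise. Hence
$$\sum_j\mathbb E\,p_j(X)\le\frac{nN(u)}{1-h(\kappa)}.\tag{11}$$

We claim that $G_j$ is close to 1 for almost all $j\in A'$:
$$\sum_j\Pr\big(j\in A',\ G_j(X,A)<1-\kappa\big)\le B\kappa tn.\tag{12}$$

To prove this, let $\Omega=(A,F,UX)$. Given $(X,W)$, the variables $\Omega$ and $Y'$ are independent. Therefore
$$I(X_j;Y'_j\mid\Omega,W)\le H(Y'_j\mid W)-H(Y'_j\mid X,W)=I(X;Y_j\mid W).$$

The left side is the expected relative entropy between the laws of $X_j$ given $(\Omega,W,Y_j')$ and given $(\Omega,W)$. When $j\in A'$, the first law is a point mass at the true value of $X_j$. The second law gives that value probability $P_j(X,U)$, because $\Omega$ determines $Y$ and $W$ is generated from $Y$. Using $\log(1/p)\ge1-p$, we get
$$I(X;Y_j\mid W)\ge\mathbb E\Big[A'_j\log\frac1{P_j(X,U)}\Big]\ge\kappa\,\mathbb E\big[A'_j(1-g_j(X,U))\big]=\kappa\,\mathbb E\big[A'_j(1-G_j(X,A))\big].$$
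The equality holds because $F$ is independent of $(X,A,A')$. Summing over $j$ and applying (8) and Markov's inequality proves (12).

### Step 3. Build the graph

Fix $x$ and $j$. Expand $g_j(x,\cdot)$ in the orthonormal product basis:
$$g_j(x,U)=\sum_{S\subseteq[n]}\hat g(S)\prod_{i\in S}\frac{U_i-u}{\sqrt{u(1-u)}}.$$
Since $g_j$ takes values in $\{0,1\}$, we have $\hat g(\varnothing)=\sum_S\hat g(S)^2=p_j$.

Now $\mathbb E[U_i-u\mid A_i]=(1-w)(A_i-t)$. Averaging over $F$ therefore gives
$$G_j(x,A)=\sum_S\rho^{|S|}\hat g(S)\prod_{i\in S}\frac{A_i-t}{\sqrt{t(1-t)}},\qquad \rho^2=\frac{(1-w)t}{u}\le\frac tu.$$
Separate the terms of degree 0, degree 1 and higher degree:
$$G_j=p_j+\sum_i c_{ij}(A_i-t)+Q_j,\qquad \sum_i c_{ij}^2\le\frac{p_j}{u(1-t)},\qquad \mathbb E_A Q_j^2\le\Big(\frac tu\Big)^2p_j.\tag{13}$$

The coefficients $c_{ij}$ depend on $x$ but not on the masks. Define
$$\Gamma_j(x)=\{i:\ c_{ij}^2\ge1-10\kappa\},\qquad d_j(x)=|\Gamma_j(x)|.$$
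By (11), (13) and $N(u)\le Bu$,
$$\frac1n\sum_j\mathbb E\,d_j(X)\le\frac{N(u)/u}{(1-10\kappa)(1-t)(1-h(\kappa))}=\frac{N(u)}u+o(1)=O(1).\tag{14}$$

If $X$ consists of independent blocks of length at most $k$, then $g_j$ depends only on the mask entries in the block containing $j$. In that case $d_j\le k$.

### Step 4. Almost every element of $A'$ has a neighbour in $A$

Let $L$ be the number of $j\in A'$ with $\Gamma_j(X)\cap A=\varnothing$. We show that
$$\mathbb E L=O(\kappa tn).\tag{15}$$
The argument is in the spirit of the Friedgut–Kalai–Naor theorem [24], but needs only second moments.

Call $j$ *heavy* for $x$ if $p_j(x)>u/\kappa$. By (11), the expected number of heavy indices is $O(\kappa n)$. Since $A'$ is independent of $X$, it contains $O(\kappa tn)$ heavy indices on average.

Now fix $x$ and an index $j$ that is not heavy. Write
$$c_i=c_{ij},\qquad \zeta_i=c_i(A_i-t),\qquad v=\sum_ic_i^2.$$
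Then $v\le2/\kappa$ and $p_j\le\kappa$. Given $X=x$, the $\zeta_i$ are independent and centred, with total variance at most $tv$. By Markov's inequality, conditionally on $X=x$,
$$\Pr(|Q_j|>\kappa)\le\frac{t^2}{u\kappa^3}\le\frac{\kappa t}{\alpha},$$
$$\Pr\Big(\Big|\sum_{i\ne i'}\zeta_i\zeta_{i'}\Big|>\kappa\Big)\le\frac{2t^2v^2}{\kappa^2}=O(\kappa t),$$
$$\Pr\Big(\sum_{i\ne i'}c_i^2c_{i'}^2A_iA_{i'}>\kappa\Big)\le\frac{t^2v^2}{\kappa}=O(\kappa t).$$
The first two bounds use second moments, and the third uses the first moment.

Suppose none of these three events occurs and $G_j\ge1-\kappa$. By (13), $\sum_i\zeta_i\ge1-3\kappa$. Squaring and removing the cross terms gives $\sum_i\zeta_i^2\ge1-7\kappa$. Since $(A_i-t)^2\le A_i+t^2$,
$$q:=\sum_{i\in A}c_i^2\ge1-7\kappa-t^2v\ge1-8\kappa.$$
Because the third event does not occur, $q^2\le q\max_{i\in A}c_i^2+\kappa$. Thus
$$\max_{i\in A}c_i^2\ge q-\kappa/q\ge1-10\kappa,$$
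so $\Gamma_j\cap A\ne\varnothing$.

An index $j\in A'$ counted by $L$ must therefore be heavy, have $G_j<1-\kappa$, or be subject to one of the three events. Together with (12), this proves (15).

### Step 5. Describe $A$ using $A'$

For each $j\in A'$ with $d_j\ge1$, choose an element $i(j)\in\Gamma_j$. Take the least element of $\Gamma_j\cap A$ if there is one, and the least element of $\Gamma_j$ otherwise. Let $\hat A$ be the set of chosen elements.

Put $d_j^+=\max(d_j,1)$. Given $(X,A')$, the set $\hat A$ takes at most $\prod_{j\in A'}d_j^+$ values. Since $A'$ is independent of $X$,
$$H(\hat A\mid X,A')\le t\sum_j\mathbb E\log d_j^+(X).\tag{16}$$

We next show that $\hat A$ is close to $A$. Clearly $|\hat A\setminus A|\le L$.

Let $b_i=|\{j\in A':i\in\Gamma_j\}|$. The map $j\mapsto i(j)$ sends $|A'|-L$ indices into $A$, and at most $b_i$ of them to any given $i$. Hence
$$|\hat A\cap A|\ge|A'|-L-\sum_iA_i(b_i-1)_+ .$$

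Given $X$, the variable $b_i$ is binomial with parameters $\nu_i=|\{j:i\in\Gamma_j\}|$ and $t$. Also $(b_i-1)_+^2\le b_i(b_i-1)$. Whatever the dependence between $A$ and $A'$, the Cauchy–Schwarz inequality gives
$$\mathbb E[A_i(b_i-1)_+\mid X]\le\sqrt t\cdot t\nu_i.$$

Now $\sum_i\nu_i=\sum_jd_j$ and $\mathbb E|A|=\mathbb E|A'|$. By (14) and (15),
$$\mathbb E|A\triangle\hat A|\le2\,\mathbb EL+t^{3/2}\sum_j\mathbb E\,d_j=O(\kappa tn).$$
Subadditivity of entropy and concavity of $h$ then give
$$H(A\triangle\hat A)\le n\,h(O(\kappa t))=O\big(\kappa tn\log(1/\varepsilon)\big)=o(1)\,tn.\tag{17}$$

The sets $\hat A$ and $A\triangle\hat A$ determine $A$. Combining (10), (16) and (17) yields
$$\frac1n\sum_j\mathbb E\log d_j^+(X)\ge\log\lambda-o(1).\tag{18}$$

Finally, let $d=d_j^+(X)$, where $j$ is uniform on $[n]$ and independent of $X$. Then (18) is the first assertion of the lemma.

Every $j\in A'$ with $d_j=0$ is counted by $L$. So $tn\Pr(d_j=0)\le\mathbb EL$, and $\Pr(d_j=0)=O(\kappa)$. With (14), this gives $\mathbb E\,d\le N(u)/u+o(1)$.

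The bound $d\le k$ for independent blocks was shown in Step 3. ∎

## 6. Scope

Theorem 1 concerns formulas that hold for all transition probabilities on given alphabets, which is the usual meaning of a capacity theorem. It does not exclude formulas for special subclasses, and it does not say that these capacities are uncomputable.

It is consistent with Li's formulas [17], whose auxiliary variables have unbounded alphabets. Indeed, it shows that this feature is unavoidable: in any correct single-letter characterization of these capacities, the auxiliary variables cannot all be bounded in terms of the channel alphabets.

The corresponding question for the two-receiver broadcast channel, and the exact capacity of the Gaussian models in [1], are not settled here.

## References

1. A. Sanderovich, M. Peleg, S. Shamai (Shitz), *Scaling laws and techniques in decentralized processing of interfered Gaussian channels*, arXiv preprint, 2008.
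2. R. Ahlswede, T. S. Han, *On source coding with side information via a multiple-access channel and related problems in multi-user information theory*, IEEE Trans. Inf. Theory 29 (1983).
3. E. C. van der Meulen, *Three-terminal communication channels*, Adv. Appl. Probab. 3 (1971).
4. T. M. Cover, A. El Gamal, *Capacity theorems for the relay channel*, IEEE Trans. Inf. Theory 25 (1979).
5. A. El Gamal, A. Gohari, C. Nair, *A strengthened cutset upper bound on the capacity of the relay channel and applications*, arXiv:2101.11139.
6. M. Mondelli, S. H. Hassani, R. Urbanke, *A new coding paradigm for the primitive relay channel*, arXiv:1801.03153.
7. J. Ponniah, *The capacity of the relay channel*, arXiv:2609.15709.
8. C. H. M. Shiu, *Counterexample to a proposed capacity characterization of the relay channel*, arXiv:2609.18727.
9. T. M. Cover, Y.-H. Kim, *Capacity of a class of deterministic relay channels*, arXiv:cs/0611053.
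10. M. Aleksic, P. Razaghi, W. Yu, *Capacity of a class of modulo-sum relay channels*, arXiv:0704.3591.
11. R. Tandon, S. Ulukus, *A new upper bound on the capacity of a class of primitive relay channels*, arXiv:0810.0747.
12. T. S. Han, K. Kobayashi, *A new achievable rate region for the interference channel*, IEEE Trans. Inf. Theory 27 (1981).
13. C. Nair, L. Xia, M. Yazdanpanah, *Sub-optimality of Han–Kobayashi achievable region for interference channels*, Proc. IEEE ISIT, 2015.
14. M. Huang, Y. Liu, Y. Liu, *Sub-optimality of Marton's inner bound for the two-receiver broadcast channel*, arXiv:2608.19869.
15. J. Körner, *The concept of single-letterization in information theory*, in Open Problems in Communication and Computation, Springer, 1987.
16. M. Agarwal, *Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels*, arXiv:1804.05977.
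17. C. T. Li, *First-order theory of probabilistic independence and single-letter characterizations of capacity regions*, arXiv:2108.07324.
18. A. J. Wilkie, *Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function*, J. Amer. Math. Soc. 9 (1996).
19. J. Körner, K. Marton, *How to encode the modulo-two sum of binary sources*, IEEE Trans. Inf. Theory 25 (1979).
20. A. Ashikhmin, G. Kramer, S. ten Brink, *Extrinsic information transfer functions: model and erasure channel properties*, IEEE Trans. Inf. Theory 50 (2004).
21. A. Montanari, *Estimating random variables from random sparse observations*, European Trans. Telecommunications 19 (2008).
22. P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, Proc. SODA, 2012.
23. Z. Zhang, R. W. Yeung, *On characterization of entropy function via information inequalities*, IEEE Trans. Inf. Theory 44 (1998).
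24. E. Friedgut, G. Kalai, A. Naor, *Boolean functions whose Fourier transform is concentrated on the first two levels*, Adv. Appl. Math. 29 (2002).
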